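# Hyperbolic groups and contracting self-similar groups embed in Brin–Thompson groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every word-hyperbolic group embeds quasi-isometrically in a Brin–Thompson group $nV$. Every contracting self-similar group, its Röver–Nekrashevych group, every finitely generated nilpotent group, and every Baumslag–Solitar group $BS(1,m)$ with $m\ge2$ also embeds in some $nV$. All of these follow from one embedding theorem for finite-state actions on regular languages. We also embed the Grigorchuk group explicitly in $3V$, and show that no single $nV$ contains all finitely generated nilpotent groups.

## 1. Introduction

Let $\mathfrak C=\{0,1\}^{\mathbb N}$. An $n$-tuple $\mathbf u$ of finite binary words determines a *brick* $\{\mathbf u\xi:\xi\in\mathfrak C^n\}$. The map $\mathbf u\xi\mapsto\mathbf u'\xi$ between two bricks is a *prefix replacement*. A *table map* is a map defined on a finite disjoint union of bricks that is a prefix replacement on each. The Brin–Thompson group $nV$ [6] consists of the bijective table maps $\mathfrak C^n\to\mathfrak C^n$. It is simple and of type $F_\infty$, and $1V$ is Thompson's group $V$.

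### Previous results

Belk, Bleak and Matucci [2] embedded every finitely generated right-angled Artin group, and hence every finitely generated virtually special group, in some $nV$. Salo [17] showed that $n=2$ suffices, using the topological full group of a full shift. These results cover many hyperbolic groups, but no non-linear one and no infinite one with property (T).

Callard and Salo [8] then found distorted elements in $2V$, and Kojima and Sheng [13] found copies of $\mathbb Q$. Sauer and Schesler [18] recently proved that $nV$ has property (T) for large $n$. Until then it was open whether all the groups $nV$ have the Haagerup property. Matte Bon [14] showed that $nV$ embeds in $mV$ only if $n\le m$.

Belk, Bleak, Matucci and Zaremsky [3] proved that hyperbolic groups and finitely generated contracting self-similar groups embed in finitely presented simple groups. Their target is a *twisted* Brin–Thompson group constructed from the given group.

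The finitely generated subgroups of $V$ were characterized by context-free actions by Bodart, D'Angeli, Perego and Rodaro [5], and independently by Jaspars. The Basilica group and groups of intermediate growth do not embed in $V$ [5].

### New results

**Theorem A.** *Each of the following groups embeds in $nV$ for some $n$.*

1. *Every word-hyperbolic group $G$. The embedding can be chosen to be quasi-isometric and to extend to the restricted wreath product $nV\wr G$.*
2. *Every contracting self-similar group, and its Röver–Nekrashevych group.*
3. *Every finitely generated virtually nilpotent group, and $BS(1,m)$ for every $m\geq2$.*

Thus the Boone–Higman embeddings of hyperbolic groups need no twisting, and the targets can be taken from a fixed sequence of simple groups of type $F_\infty$. Belk and Zaremsky [4] constructed a simple group of type $F_\infty$ containing every $nV$. By Theorem A, that one group contains all hyperbolic groups and all contracting self-similar groups.

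Part 2 gives infinite finitely generated torsion subgroups of $nV$. This contradicts Theorem 1.1 of the preprint [13], which asserts that $nV$ is torsion locally finite. Section 2 therefore gives a short, independent embedding of the Grigorchuk group in $3V$, which can be checked by hand.

To state the general theorem, call a relation on words *regular* if a synchronous finite automaton accepts it, with shorter words padded on the right. An *automatic system* $(L,S)$ consists of:

- a nonempty prefix-closed regular language $L$;
- a finite set $S$ of partial bijections of $L$ with regular graphs, closed under inversion.

Make $L$ a graph by joining $v$ to each $sv$ and to each of its one-letter extensions in $L$. This graph is connected and has bounded degree. Let $d$ be its metric, and write $v[j]$ for the prefix of $v$ of length $j$. The system is *contracting* if the following holds.

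> **(C)** There is $\delta\ge1$ such that for every $r$ there is $\ell$ with $d(u[j],v[j])\le\delta$ whenever $d(u,v)\le r$ and $0\le j\le\min(|u|,|v|)-\ell$.

Let $[[S]]$ be the group of permutations of $L$ that are finite unions, with disjoint domains, of compositions of elements of $S$.

**Theorem B.** *Let $(L,S)$ be a contracting automatic system. There are $n\geq1$, a finite nonempty set $E$, and bricks $R(v,\eta)\subseteq\mathfrak C^n$, indexed by $L\times E$, with the following properties.*

1. *The bricks are pairwise disjoint and their union $Y$ is dense.*
2. *For $s\in S$, let $\tilde s$ be the union of the prefix replacements $R(v,\eta)\to R(sv,\eta)$ over all $v\in\operatorname{dom}s$ and $\eta\in E$. There is a table map $\hat s$ whose restriction to $Y\cap\operatorname{dom}\hat s$ is $\tilde s$.*
3. *The uniform measure of $R(v,\eta)$ decays exponentially in $|v|$.*

*In particular, $[[S]]$ embeds in $nV$.*

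The last assertion follows from the first two. Property 2 passes to compositions. It also passes to unions with disjoint domains, since an open set that misses $Y$ is empty. So each $g\in[[S]]$ gives a table map $\hat g$ whose domain is closed and contains $Y$, hence is $\mathfrak C^n$. By density $g\mapsto\hat g$ is a homomorphism, and it is injective because the bricks are disjoint.

In contrast to Salo's theorem for right-angled Artin groups, the dimension in Theorem A cannot be uniform.

**Theorem C.** *The integer Heisenberg group of Hirsch length $2n+1$ does not embed in $nV$.*

We do not know whether a single $n$ suffices for all hyperbolic groups.

### Method

Think of a point of $\mathfrak C^n$ as $n$ stacks of bits. We may add a finite *control state*. Indeed, every nonempty finite set $A$ has a complete binary prefix code, consisting of the empty word if $|A|=1$. Such a code identifies $A\times\mathfrak C^n$ with $\mathfrak C^n$, compatibly with table maps.

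There are two difficulties. First, $v$ must be stored so that each $s\in S$ changes only the tops of the stacks. Section 3 does this, in the spirit of the embeddings of hyperbolic groups in products of trees [7].

Second, the relations must hold for *all* stack contents, including those that encode nothing. Conveyor belts play this role in [17]. Here we use a finite quotient of a product of free groups to give a meaning to a dense set of stack contents (Sections 4–6). The group being embedded need not be residually finite.

## 2. The Grigorchuk group in $3V$

This section illustrates the stack viewpoint and is not used later.

The Grigorchuk group $\mathcal G=\langle a,b,c,d\rangle$ is an infinite torsion group generated by four involutions [15]. It acts faithfully on the binary sequences with infinitely many zeros. The generator $a$ flips the first letter. On a sequence beginning with $1^k0$, the generators $b,c,d$ flip the next letter, except that they do nothing when $k\equiv2,1,0\pmod 3$ respectively.

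**Proposition.** *$\mathcal G$ embeds in $3V$.*

*Proof.* A *configuration* consists of a state $(p,\epsilon)\in\mathbb Z/3\times\{\pm1\}$ and three infinite stacks of nonnegative integers, indexed by $\mathbb Z/3$. A *reading step* pops the top entry $k$ of stack $p$, outputs $1^k0$, and moves to the state $(p+\epsilon',\epsilon')$, where $\epsilon'=(-1)^k\epsilon$. A step can be undone if its output is known. Every sequence with infinitely many zeros is the output of some configuration.

Define a map $\alpha$ on configurations as follows, where $k$ is the top of stack $p$.

- If $k>0$, decrease it by one and push $0$ on stack $p+\epsilon$.
- If $k=0$, pop it and increase the top of stack $p+\epsilon$ by one.

In both cases the new state is $(p+\epsilon,-\epsilon)$. The two cases are mutually inverse. In the first, two steps from the new configuration output $0\,1^{k-1}0$ and reach the same configuration as one step from the old one. So $\alpha$ flips the first output letter.

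Define $\beta$ as follows. Change the stacks as $\alpha$ would in the state $(p+\epsilon',\epsilon')$, which does not touch stack $p$, and replace the state by $(p,-\epsilon)$. Since $p+2\epsilon'=p-\epsilon'$, applying $\beta$ and then a reading step is the same as applying a reading step and then $\alpha$. So $\beta$ flips the output letter after the first zero.

Let $a$ act as $\alpha$. Let $b,c,d$ act as $\beta$ or trivially, according to $k\bmod 3$ as above. A word in the generators then acts on outputs as it does in $\mathcal G$. Moreover, the readings of a configuration and of its image reach a common configuration after outputting equally many letters. If the word is trivial in $\mathcal G$, the outputs agree, and undoing the steps shows that the configuration is fixed. We have a faithful action of $\mathcal G$.

Encode the entry $6q+r$, with $0\le r<6$, as $c_r1^q0$, where $c_0,\dots,c_5$ is a complete prefix code. Encoded stacks are dense in $\mathfrak C$. A bounded prefix shows the top entry modulo $6$ and whether it is zero. Incrementing, decrementing, and pushing or popping a zero are table maps. So the generators extend to table maps, and the relations persist by density. ∎

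## 3. Anchors and stack names

Throughout Sections 3–6, $(L,S)$ is a fixed contracting automatic system. Elements of $L$ are called *vertices*. "Bounded" means bounded independently of the vertices involved.

### Levels and regularity

By the pumping lemma, there is $c\geq1$ such that the lengths of adjacent vertices differ by at most $c$. Choose $\ell\ge c$ as in (C) for $r=20\delta$.

The *level* of $v$ is $h(v)=\lfloor|v|/\ell\rfloor$. Its *ancestors* are $v_k=v[k\ell]$ for $k<h(v)$, and $v_{h(v)}=v$. Thus

$$d(u,v)\le20\delta,\quad k<\min(h(u),h(v))\quad\Longrightarrow\quad d(u_k,v_k)\le\delta.\tag{1}$$

Regular relations are closed under first-order definitions, with quantifiers ranging over words in any finite alphabets [11, §1.4]. In particular, ancestry, equality of levels, lexicographic order, and $d(u,v)\le r$ for fixed $r$ are regular. A *regular function* will mean a function with finite range and regular fibres.

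The *$r$-tube* of $u$ consists of the vertices $v$ with $h(v)\le h(u)$ and $d(v,u_{h(v)})\le r$. It has boundedly many vertices on each level, which can be listed lexicographically. A function from the tube to a fixed finite set can therefore be written as an auxiliary word, with the data for level $k$ in position $k\ell$. Evaluation of such a function is a regular relation.

Hence first-order definitions may also quantify over functions from a tube to a fixed finite set. The same holds for functions on fixed-length tuples of tube vertices of a common level.

**Lemma 1.** *Let $\to$ be a regular relation on $L$ of bounded out-degree. Suppose that $u\to v$ implies $h(v)<h(u)$ and $d(v,u_{h(v)})\le3\delta$. Then there is a regular function $\nu$ on $L$ with $\nu(u)\ne\nu(v)$ whenever $u\to v$.*

*Proof.* By induction on the level, let $\nu(u)$ be the least positive integer outside $\{\nu(v):u\to v\}$. This function is bounded. By (1), the $4\delta$-tube of $u$ is closed under $\to$. So $\nu(u)=i$ if and only if some function on this tube satisfies the recursion and takes the value $i$ at $u$. This is a regular condition. ∎

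The next proof adapts the colouring trick of Cole and Vishkin [9].

**Lemma 2.** *There is a regular function $\chi:L\to I$ that takes different values on any two distinct vertices of the same level at distance at most $4\delta$.*

*Proof.* Call two such vertices $u,v$ *rivals*. If $u_0=v_0$, call their common ancestor of greatest level a *fork* of $u$. Put $p\to p'$ if $p,p'$ are forks of a common vertex and $h(p')<h(p)$.

Suppose that $p=u_j\to p'$, where $p'$ is the fork of the rivals $u,v$. Then $p'$ is the last common ancestor of $p$ and $v_j$, and $d(p,v_j)\le\delta$. So the out-degree is bounded. Lemma 1 gives a regular function $\nu'$ that is injective on the forks of each vertex.

Let $\chi(u)$ consist of $u_0$ and the set of pairs $(\nu'(u_j),a)$, where $u_j$ is a fork of $u$ and $u_{j+1}=u_ja$. Since $|a|<2\ell$, this is a regular function. Rivals either have different level-zero ancestors, or attach different words $a$ to the value of $\nu'$ at their fork. ∎

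Fix a linear order on the finite set $I$ of colours.

### Clouds and anchors

A *cloud* of level $k$ is a tuple $x=(x^i)_{i\in I}$ of level-$k$ vertices at pairwise distances at most $\delta$. Let $\Omega_k$ be the finite set of such clouds, and put $\Omega=\bigsqcup_k\Omega_k$. Write $\Delta v$ for the constant cloud at $v$. Put
$$d(x,y)=\max_{i,j}d(x^i,y^j),\qquad d(x,v)=d(x,\Delta v).$$
These quantities satisfy the triangle inequality.

By Lemma 2, there is at most one vertex of colour $i$ and level $h(v)$ within $2\delta$ of $v$. Let $\rho_i(v)$ be that vertex if it exists, and $v$ otherwise. For $x\in\Omega_k$ with $k\geq1$, define the *parent*
$$Px=\big((\rho_i(x^i))_{k-1}\big)_{i\in I}.$$
For clouds $x,y$ and a vertex $v$, all of level $k\ge1$, (1) gives

$$d(x,y)\le16\delta\ \Rightarrow\ d(Px,Py)\le\delta,\qquad d(x,v)\le16\delta\ \Rightarrow\ d(Px,v_{k-1})\le\delta.\tag{2}$$

In particular $Px$ is a cloud. Each cloud has boundedly many children. Write $x_j=P^{k-j}x$ for the ancestors of $x\in\Omega_k$. By (2), they lie in the $\delta$-tube of any coordinate of $x$, so ancestry of clouds is regular.

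A *candidate* for $x$ is a vertex $t$ of the same level with $d(t,x^{\chi(t)})\le\delta$. Every coordinate of $x$ is a candidate, and there is at most one candidate of each colour. The *anchor* $t(x)$ is the candidate of least colour. It satisfies $d(x,t(x))\le2\delta$.

The *block* $B(x)$ is the lexicographically ordered list of clouds of the same level within $3\delta$ of $t(x)$. It has bounded length and depends only on $t(x)$. By (2),

$$x\in B(x),\qquad P(B(x))\subseteq B(Px).\tag{3}$$

Call two clouds *near* if they have the same level and distance at most $6\delta$. Any two clouds in a block are near, and corresponding ancestors of near clouds are near. For near $x,y\in\Omega_K$, put
$$D(x,y)=\{k\le K:t(x_k)\ne t(y_k)\}.$$

**Lemma 3.** *$|D(x,y)|\le|I|+1$.*

*Proof.* Let $k\in D(x,y)$ with $k<K$, so that $d(x_k,y_k)\le\delta$. Let $i$ be the smaller of the two anchor colours, say the colour of $t=t(x_k)$.

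If $x_k^i=y_k^i$, then $t$ would be a candidate for $y_k$, and hence its anchor. So $x_k^i\ne y_k^i$. On the other hand $\rho_i(x_k^i)=t=\rho_i(y_k^i)$, so $x_j^i=y_j^i$ for all $j<k$.

Thus $k$ is the least level at which the $i$-th coordinates differ. Each colour therefore accounts for at most one $k$. ∎

**Lemma 4.** *There is a regular function $\nu:\Omega\to\{1,\dots,n\}$, depending only on the anchor, with the following property. If $x,y\in\Omega_K$ are near, $k\in D(x,y)+\{0,1,2\}$, and $k<j\le K$, then*
$$\nu(x_j)\notin\{\nu(x_k),\nu(y_k)\}.$$

*Proof.* For all near $x,y\in\Omega_K$ and all $k\in D(x,y)+\{0,1,2\}$ with $k<K$, put $t(x)\to t(x_k)$ and $t(x)\to t(y_k)$. This relation is regular. Given $t(x)$, there are boundedly many choices of $x$ and $y$, so Lemma 3 bounds the out-degree.

Both $x$ and $y$ are within $8\delta$ of $t(x)$. By (2), both $x_k$ and $y_k$ are within $\delta$ of $t(x)_k$, so their anchors are within $3\delta$ of it. Apply Lemma 1 and compose with the anchor map. The claim for $j$ follows by considering the near pair $x_j,y_j$. ∎

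We call $\nu(x)$ the *name* of $x$. The number $n$ of names is the $n$ of Theorem B.

## 4. Coordinates in a product of free groups

We define four regular functions of a cloud $x$.

- The value $\sigma(x)$ consists of $\nu(x)$ and the position of $x$ in $B(x)$.
- The value $e(x)$ is the lexicographic position of $x$ among the children of $Px$. On level zero it is the position of $x$ in $\Omega_0$.
- The *token* $a(x)$ consists of $\nu(x)$ and the list of pairs $(e(b),\sigma(Pb))$ for $b\in B(x)$. On level zero, a special symbol replaces $\sigma(Pb)$. The token depends only on $t(x)$.
- The *label* is $\lambda(x)=(\sigma(x),a(x))$. It determines $e(x)$, whether the level is zero, and $\sigma(Px)$ if it is not.

The *label word* of $x\in\Omega_K$ is $\lambda(x_0)\cdots\lambda(x_K)$. It determines $x$, through the numbers $e(x_k)$.

Let $F_i$ be the free group on the tokens of name $i$, and let $W=F_1\times\dots\times F_n$. Put
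$$w(x)=a(x_0)a(x_1)\cdots a(x_K)\in W,\qquad\omega(x)=(w(x),\sigma(x)).$$
The group $W$ acts on such pairs by left multiplication on the first entry.

**Lemma 5.**

1. *The map $\omega$ is injective.*
2. *On near pairs, $(x,y)\mapsto w(x)^{-1}w(y)$ is a regular function. In particular, its range $\Lambda$ is finite.*
3. *Let $x,x'$ be near, let $y,y'$ be arbitrary clouds, and let $g\in W$. If $\omega(y)=g\omega(x)$, $\omega(y')=g\omega(x')$ and $\lambda(y)=\lambda(x)$, then $\lambda(y')=\lambda(x')$.*

*Proof.* (1) Each coordinate of $w(x)$ is a positive word, and coordinate $\nu(x)$ ends in $a(x)$. So $\omega(x)$ determines $\lambda(x)$, and then $\omega(Px)$ if the level is positive. By induction it determines the label word.

(2) Let $D=D(x,y)$. By Lemma 4, each $a(x_k)$ with $k\in D$ commutes with all later factors of $w(x)$, and likewise for $y$. The factors with indices outside $D$ agree. Hence
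$$w(x)^{-1}w(y)=\Big(\prod_{k\in D}a(x_k)\Big)^{-1}\prod_{k\in D}a(y_k).$$
By Lemma 3 these lists of tokens have bounded length, and they are first-order definable from $(x,y)$.

(3) We have $\sigma(y')=\sigma(x')$, so it remains to compare tokens. Let $i=\nu(x')=\nu(y')$, and let $K$ be the level of $x$. By Lemma 4, neither $x_k$ nor $x'_k$ has name $i$ when $k\in D(x,x')$ and $k<K$. So coordinate $i$ of
$$w(y)^{-1}w(y')=w(x)^{-1}w(x')$$
equals $a(x')$ if $\nu(x)\ne i$, and equals $a(x)^{-1}a(x')$ if $\nu(x)=i$.

In the second case, coordinate $i$ of $w(y)$ ends in $a(y)=a(x)$. In both cases, therefore, coordinate $i$ of $w(y')$ is a positive word ending in $a(x')$. It also ends in $a(y')$, so the tokens agree. ∎

### Shapes and contexts

Write $B(x)=(b_1,\dots,b_r)$ and $o(x)=w(b_1)$. The *shape* of $x$ is the list
$$\operatorname{sh}(x)=\big(o(x)^{-1}\omega(b_i)\big)_{i\le r}.$$
The *context* $\kappa(x)$ consists of $\operatorname{sh}(x)$ and the labels $\lambda(b_i)$. If the level is positive, it also includes $\operatorname{sh}(Px)$ and the position $\pi(i)$ of each $Pb_i$ in $B(Px)$, which exists by (3).

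By Lemma 5(2), shape and context are regular functions. The context depends only on $t(x)$ and $t(Px)$.

### Instructions

Let $s\in S$ and $v\in\operatorname{dom}s$. Put $x=\Delta v$ and $x'=\Delta(sv)$, of levels $K$ and $K'$. Then $|K-K'|\le1$. Let $J=\min(K,K')-1$, and suppose $J\ge0$.

By (1) and (2), we have $d(x_J,x'_J)\le3\delta$, so these two clouds are near. Put
$$D=D(x_J,x'_J)\cup\{J+1,\dots,\max(K,K')\}.$$
Let $D_1$ and $D_2$ be the intersections of $D+\{0,1\}$ and $D+\{0,1,2\}$ with $[0,\max(K,K')]$. These sets have bounded size. Lemma 4 gives

$$k\in D_2,\quad k<j\le J\quad\Longrightarrow\quad\nu(x_j)\ne\nu(x_k)\ \text{ and }\ \nu(x'_j)\ne\nu(x'_k).\tag{4}$$

The *instruction* $\operatorname{In}_s(v)$ consists of $\sigma(x')$ and a list with one entry for each $k\in D_2$, in increasing order. The entry does not record $k$ itself. It records:

- the truth values of $k\in D$, of $k-1\in D$, and of $k\le J$;
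- $\nu(x_k)$ and $\kappa(x_k)$, if $k\le K$;
- $\nu(x'_k)$ and $\kappa(x'_k)$, if $k\le K'$;
- $o(x_k)^{-1}o(x'_k)$, if $k\le J$.

The last item is a product of three increments as in Lemma 5(2), obtained by passing through $x_k$ and $x'_k$. Give $\operatorname{In}_s(v)$ one special value if $v\notin\operatorname{dom}s$, and another if $J<0$. Then $\operatorname{In}_s$ has finite range and is first-order definable, so it is a regular function.

### Types

If we pad each label to length $\ell$, the relation between a cloud and its label word is regular. Hence the label words of any regular set of clouds form a regular language.

It follows that there is a complete deterministic finite automaton whose state $\tau(x)$, after reading the label word of $x$, has the following property.

> **(T1)** The *type* $\tau(x)$ determines $\sigma(x)$, $\kappa(x)$, and whether $x$ is constant. If $x=\Delta v$, it also determines $\operatorname{In}_s(v)$ for every $s\in S$.

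Nonempty prefixes of label words are label words. So we may arrange that a nonempty word leads to a sink state $\bot$ exactly when it is not a label word. Write $q\cdot\lambda$ for the transition function. Then:

> **(T2)** If $x$ has a child $y$ with label $\lambda$, that child is unique and $\tau(x)\cdot\lambda=\tau(y)$. Otherwise $\tau(x)\cdot\lambda=\bot$.

Let $Q=\tau(\Omega)\cup\{\bot\}$. Note that contexts and instructions were defined before types and do not refer to them.

## 5. Patterns and links

For $m\ge0$ and $g\in W$, define $f_{m,g}:\Omega\to Q$ by
$$f_{m,g}(x)=\begin{cases}\tau(y)&\text{if }y\in\Omega_m\text{ and }\omega(y)=g\omega(x),\\ \bot&\text{if there is no such }y.\end{cases}$$
Let $Z(x)$ be the set of restrictions of these functions to the list $B(x)$. We call its elements *patterns*.

The set $Z(x)$ is finite and depends only on $\operatorname{sh}(x)$. It contains the *blank* pattern $(\bot,\dots,\bot)$, because $W$ is infinite and $\Omega_m$ is finite.

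**Lemma 6.** *Let $x$ have positive level, and let $z^-\in Z(Px)$. Then the list $z$ given by $z_i=z^-_{\pi(i)}\cdot\lambda(b_i)$ belongs to $Z(x)$.*

*Proof.* Let $z^-$ be the restriction of $f_{m,g}$. By (T2), $z_i\ne\bot$ exactly when there is $y\in\Omega_{m+1}$ with $\omega(Py)=g\omega(Pb_i)$ and $\lambda(y)=\lambda(b_i)$. In that case $z_i=\tau(y)$.

A label determines the token and the values of $\sigma$ on the cloud and on its parent. So this pair of conditions is equivalent to
$$\omega(y)=g\omega(b_i)\quad\text{and}\quad\lambda(y)=\lambda(b_i).$$
If they hold for no $i$, then $z$ is blank. If they hold for one $i$, then by Lemma 5(3) the first condition implies the second for every index. In that case $z$ is the restriction of $f_{m+1,g}$. ∎

There are finitely many shapes. Choose $M$ such that every pattern of every shape is obtained with $m\le M$.

Since $W$ is residually finite, it has a finite quotient $\overline W$ in which all nontrivial elements of the finite set
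$$\{w(y)\,\mu\,w(y')^{-1}:\ y,y'\text{ of level at most }M,\ \mu\in\Lambda\}$$
survive. Bars denote images in this quotient. As $1\in\Lambda$, the map $\bar\omega$ is injective on clouds of level at most $M$. For $m\le M$ and $\gamma\in\overline W$, define $\bar f_{m,\gamma}$ in the same way as $f_{m,g}$, using the equation $\bar\omega(y)=\gamma\bar\omega(x)$.

**Lemma 7.** *The set $Z(x)$ consists exactly of the blank pattern and the restrictions to $B(x)$ of the functions $\bar f_{m,\gamma}$.*

*Proof.* Suppose that $\omega(y)=g\omega(b)$, where $y\in\Omega_m$, $m\le M$ and $b\in B(x)$. We claim that $f_{m,g}$ and $\bar f_{m,\bar g}$ agree on $B(x)$.

For $b'\in B(x)$ we have $gw(b')=w(y)\mu$ with $\mu\in\Lambda$. By the choice of $\overline W$, the equations $\bar\omega(y')=\bar g\bar\omega(b')$ and $\omega(y')=g\omega(b')$ are equivalent for $y'\in\Omega_m$. This proves the claim.

Every nonblank pattern in $Z(x)$ arises from such $y,g,b$. Conversely, if $\bar\omega(y)=\gamma\bar\omega(b)$, the claim applies to the lift $g=w(y)w(b)^{-1}$ of $\gamma$. ∎

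A *link* is one of the symbols $\mathsf{copy}$ and $\mathsf{blank}$, or a pair $(m,\gamma)$ with $0\le m\le M$ and $\gamma\in\overline W$. There are finitely many links.

Given a context $\kappa=\kappa(x)$, a link $\beta$, and $z^-\in Z(Px)$, define $\Phi_\kappa(\beta,z^-)\in Z(x)$ as follows.

- For $\beta=\mathsf{copy}$, it is the pattern of Lemma 6.
- For $\beta=\mathsf{blank}$, it is the blank pattern.
- For $\beta=(m,\gamma)$, it is the restriction of $\bar f_{m,\gamma\bar o(x)^{-1}}$ to $B(x)$.

This depends on $x$ only through $\kappa$. On level zero we omit $z^-$ and forbid $\mathsf{copy}$. Put
$$\operatorname{Lk}(\kappa,z,z^-)=\{\beta:\Phi_\kappa(\beta,z^-)=z\}.$$
Lemma 7 gives the property that will let us decode arbitrary stacks:

> **(∗)** For all $z\in Z(x)$ and all $z^-\in Z(Px)$, the set $\operatorname{Lk}(\kappa,z,z^-)$ contains a link other than $\mathsf{copy}$.

This holds on level zero as well. Fix a complete binary prefix code for the pattern set of each shape, and one for each set $\operatorname{Lk}(\kappa,z,z^-)$. By (∗), a codeword for $\mathsf{copy}$ is never empty.

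## 6. Proof of Theorem B

### The bricks

Let $E$ be the set of sequences of links $\eta=(\eta_k)_{k\ge0}$ such that $\eta_0\ne\mathsf{copy}$ and, for some $m=m(\eta)\le M$,
$$\eta_m=(m,1),\qquad\eta_k=\mathsf{copy}\quad\text{for all }k>m.$$
This set is finite and nonempty. Define $f^\eta:\Omega\to Q$ by induction on the level $k$ of $x$:
$$f^\eta(x)=\begin{cases}f^\eta(Px)\cdot\lambda(x)&\text{if }\eta_k=\mathsf{copy},\\ \bot&\text{if }\eta_k=\mathsf{blank},\\ \bar f_{m',\gamma}(x)&\text{if }\eta_k=(m',\gamma).\end{cases}$$
Then $f^\eta=\tau$ on all levels $k\ge m(\eta)$.

Let $v\in L$ and $\eta\in E$. Put $x=\Delta v$ and $K=h(v)$, and first suppose $K\ge m(\eta)$.

For $k\le K$, let $z^{(k)}$ be the restriction of $f^\eta$ to $B(x_k)$. Put $\beta_k=(m',\gamma\bar o(x_k))$ if $\eta_k=(m',\gamma)$, and $\beta_k=\eta_k$ otherwise. By induction $z^{(k)}\in Z(x_k)$, and

$$z^{(k)}=\Phi_{\kappa(x_k)}\big(\beta_k,z^{(k-1)}\big).\tag{5}$$

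*Record $k$* is the codeword of $z^{(k-1)}$, followed by the codeword of $\beta_k$ in $\operatorname{Lk}(\kappa(x_k),z^{(k)},z^{(k-1)})$. The first part is omitted when $k=0$. For fixed $\eta$, record $k$ depends only on $t(x_k)$ and $t(x_{k-1})$.

Starting with empty stacks, push record $k$ on stack $\nu(x_k)$, for $k=0,1,\dots,K$ in that order. Use the control state $(\tau(x),z^{(K)})$. This control state and these $n$ prefixes define the brick $R(v,\eta)$.

Each of the finitely many pairs $(v,\eta)$ with $h(v)<m(\eta)$ gets a private control state, and its brick has empty prefixes. Let $A$ be the finite set of all control states used. We work in $A\times\mathfrak C^n$.

Each record $k$ with $M<k\le K$ is nonempty. So $R(v,\eta)$ has measure at most $2^{M-h(v)}$. This proves assertion 3.

### Disjointness and density

We describe a reader that decodes a point whose control state is not private. It resembles the stack representation of a Markov chain [10].

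A *reader state* is a pair $(q,z)$ such that, for some cloud $x$, we have $q=\tau(x)$, $z\in Z(x)$, and the entry of $z$ at the position of $x$ is $q$. The reader starts in the control state, which has this form.

By (T1), the type $q$ determines a name $\nu$, a position $i$, and a context $\kappa$. From stack $\nu$, the reader pops the codeword of a pattern $z^-$ of the parent shape, unless $\kappa$ is a level-zero context. It then pops the codeword of a link $\beta\in\operatorname{Lk}(\kappa,z,z^-)$. The codes are complete, so this is always possible.

**Case 1: $\beta=\mathsf{copy}$.** Let $q^-=z^-_{\pi(i)}$, and let $\lambda$ be the $i$-th label in $\kappa$. Then $q^-\cdot\lambda=q\ne\bot$, so $q^-$ is the type of a cloud.

By (T2), every cloud $y$ of type $q^-$ has a unique child with label $\lambda$, and that child has type $q$. The child therefore has context $\kappa$ and position $i$. Hence $z^-\in Z(y)$, and $y$ has position $\pi(i)$ in its block. So $(q^-,z^-)$ is a reader state, and the reader continues from it.

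**Case 2: $\beta\ne\mathsf{copy}$.** Since $z_i=q\ne\bot$, the link is a pair $(m,\gamma)$. There is a unique $y\in\Omega_m$ such that $\bar\omega(y)$ is the $\gamma$-translate of the image of the $i$-th shape entry, and $\tau(y)=q$.

By (T1), that shape entry is $o(y)^{-1}\omega(y)$. Therefore
$$\gamma=\bar o(y).\tag{6}$$

Set $x_m=y$. Going back through the preceding copy steps, take the children described in Case 1. This gives clouds $x_{m+1},\dots,x_K$ whose types are those the reader visited. The type of $x_K$ is the one in the control state, so $x_K=\Delta v$ for a vertex $v$.

If $m>0$, the reader now knows $z^{(m-1)}=z^-$ and the actual ancestors $x_{m-1},\dots,x_0$. Using their names and contexts, it pops and decodes records $m-1,\dots,0$ in turn. Then it halts.

**Interpretation of the result.** Convert the links $\beta_k$ that were read into links $\eta_k$ by removing the right factors $\bar o(x_k)$. Put $\eta_k=\mathsf{copy}$ for $k>K$. By (6), $\eta_m=(m,1)$, so $\eta\in E$.

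The patterns that were read satisfy (5). By induction on $k$, they are the restrictions of $f^\eta$. Hence the point lies in $R(v,\eta)$.

Conversely, on any point of a non-private brick $R(v,\eta)$, the reader pops precisely the defining records and returns $(v,\eta)$. So the bricks are pairwise disjoint, and their union $Y$ contains every point on which the reader halts.

For density, take a brick $U$ with a non-private control state, and suppose the reader never halts on some point of $U$. Each copy step consumes at least one bit. Eventually, therefore, a step begins on a stack whose prefix prescribed by $U$ has already been consumed. By (∗), we can alter the unread part of that stack so that this step falls under Case 2. The altered point lies in $U\cap Y$. This proves assertion 1.

### The generators are table maps

Fix $s\in S$ and a point of $R(v,\eta)$. The control state tells us whether $v\in\operatorname{dom}s$. Suppose it is, and use the notation $x,x',K,K',J,D,D_1,D_2$ of Section 4. Exclude for now the finitely many bricks with $J<M$. The control state then gives $z^{(K)}$ and $\operatorname{In}_s(v)$.

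Primes will denote the data of $(sv,\eta)$. If $k\le\max(K,K')$ and $k\notin D_1$, the anchors of the ancestors of $x$ and $x'$ agree on levels $k$ and $k-1$. So record $k$ and its stack are the same for $(v,\eta)$ and $(sv,\eta)$. We replace the other records in three steps.

*Step 1: remove the old records.* First decode and pop records $K,\dots,J+1$. Each is on top of its stack when its turn comes. The pattern $z^{(k)}$ needed to decode record $k$ comes from the control state or from the record just popped.

By (4), every record $k\in D_2$ with $k\le J$ is now on top of its stack. Read its first part $z^{(k-1)}$, for which the context suffices.

If $k\in D_1$ and $k\le J$, then $k+1\in D_2$, so $z^{(k)}$ is known. We can therefore decode all of record $k$, and we pop it. We now know $z^{(k-1)}$ and $\beta_k$ for every $k\in D_1$ with $k\le K$.

*Step 2: compute the new records.* Go through the indices $k\in D_1$ with $k\le K'$ in increasing order.

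If $k>J$, then $k>M$, so $\beta'_k=\mathsf{copy}$. If $k\le J$ and $\beta_k$ is a pair, obtain $\beta'_k$ by multiplying its group entry on the right by the image of $o(x_k)^{-1}o(x'_k)$. Otherwise $\beta'_k=\beta_k$.

For $k>0$, the pattern $z'^{(k-1)}$ has already been computed if $k-1\in D$. If $k-1\notin D$, then $k\le J+1\le K$, and $z'^{(k-1)}$ equals the known pattern $z^{(k-1)}$. Now (5) gives $z'^{(k)}$, and hence the new record $k$.

*Step 3: write.* Push the new records on the stacks $\nu(x'_k)$, in increasing order of $k$. By (4), no record with index outside $D_1$ belongs above any of them, so the order in each stack is correct.

The new control state consists of $z'^{(K')}$ and its entry at the position of $x'$. That entry is $\tau(x')$, because $K'>M$.

These steps carry out the prefix replacement $R(v,\eta)\to R(sv,\eta)$. They use only the control state and the first $N$ bits of each stack, for some constant $N$.

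Enlarge $N$ so that each excluded brick is a union of bricks whose prefixes all have length $N$. On the points of $Y$ in any brick with such prefixes, $\tilde s$ is either nowhere defined, or everywhere given by a single prefix replacement. These finitely many replacements define $\hat s$. This proves assertion 2, and Theorem B. ∎

## 7. Proof of Theorem A

### Hyperbolic groups

Let $G$ be hyperbolic, and let $L$ be the language of ShortLex normal forms for a finite symmetric generating set. It is prefix-closed and regular, and right multiplication by each generator has a regular graph [11, §§2.5 and 3.4]. Let $S$ consist of these multiplications. The associated graph is the Cayley graph.

Choose $\delta\geq1$ such that geodesic triangles are $\delta$-thin in the tripod sense. Then $d(u[j],v[j])\le\delta$ for $j\le(|u|+|v|-d(u,v))/2$, which gives (C). The action $g:v\mapsto vg^{-1}$ embeds $G$ in $[[S]]$, and so in $nV$.

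The element $\hat g$ maps $R(1,\eta)$ onto $R(g^{-1},\eta)$, whose measure is exponentially small in $|g|$. Each element of a finite generating set of $nV$ changes measures by a bounded factor. So the word length of $\hat g$ is at least linear in $|g|$, and the embedding is quasi-isometric.

The elements of $nV$ supported in $R(1,\eta)$ form a copy of $nV$. The $G$-translates of this brick are pairwise disjoint, so this copy and $G$ generate $nV\wr G$.

### Contracting self-similar groups

Let $X$ be a finite alphabet with at least two letters, one of which is $0$. A group $G\le\operatorname{Aut}(X^*)$ is *self-similar* if $g(u\xi)=g(u)\,g|_u(\xi)$ with $g|_u\in G$ for all $g$ and $u$. It is *contracting* if there is a finite set $N\subseteq G$ that contains $g|_u$ for each $g$ and all sufficiently long $u$. We may take $N$ to be symmetric, closed under sections, and to contain $1$ [15].

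The Röver–Nekrashevych group $V(G)$ [16] consists of the homeomorphisms of $X^{\mathbb N}$ given on finitely many cones by $u\xi\mapsto u'g(\xi)$ with $g\in G$. It contains $G$. After subdividing the cones, we may assume $g\in N$.

Let $T$ be the shift, and put
$$O=\{u\,g(0^\infty):u\in X^*,\ g\in G\}=\{u\,g(0^\infty):u\in X^*,\ g\in N\}.$$
This set is dense and invariant under $T$ and $V(G)$. Its points are eventually periodic, and its set $\Pi$ of periodic points is finite.

For $\xi\in O$, let $k=k(\xi)$ be least with $T^k\xi\in\Pi$. Encode $\xi$ by the word $(T^k\xi)\,\xi_k\cdots\xi_1\in\Pi X^*$. These words and the empty word form a prefix-closed regular language $L$, since the only constraint concerns the first two letters.

Let $S$ consist of the elements of $N$ and the maps $\xi\mapsto a\xi$ for $a\in X$, all acting on $O$, together with their inverses and the identity map of the empty word. Then $V(G)\le[[S]]$, with the empty word fixed.

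*Regularity.* The map $\xi\mapsto a\xi$ appends a letter, with finitely many exceptions.

For $g\in N$, consider the pairs of words $\big(p\,u^{\mathrm{rev}},\ p'\,g(u)^{\mathrm{rev}}\big)$ with $p,p'\in\Pi$ and $p'=g|_u(p)$. They form a regular relation, because an automaton can guess the sections in $N$.

Let $c'$ be the maximum of $k(g'p)$ over $g'\in N$ and $p\in\Pi$. Then $|k(g\xi)-k(\xi)|\le c'$. So the graph of $g$ on $L$ is obtained from this relation by normalizing initial segments of bounded length. It is therefore regular.

*Contraction.* Suppose that $d(u,v)\le r$ and $|u|,|v|>cr$, with $c$ as in Section 3. A shortest path from $u$ to $v$ then avoids the empty word. So the encoded points $\xi,\xi'$ differ by a composition of at most $r$ elements of $S$.

Apply the contracting property to the finite set of products of $r$ elements of $N$. It gives $k_0\geq r$, depending only on $r$, such that for each $k\ge k_0$,
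$$T^{k+e}\xi'=g(T^k\xi)\quad\text{for some }g\in N\text{ and }|e|\le r.$$
The codeword of $T^{k+e}\xi'$ is a prefix of $v$ or has length one. Hence, for $j\le\min(|u|,|v|)-k_0$, the vertex $u[j]$ is within distance $2$ of some $v[i]$. Then $|i-j|\le2c$, so (C) holds with $\delta=2+2c$.

Theorem B now proves part 2.

### Nilpotent groups

A group with a finite-index subgroup that embeds in $nV$ itself embeds in $nV$ [2]. Every finitely generated virtually nilpotent group has a finite-index subgroup that embeds in a unitriangular group $U=UT_k(\mathbb Z)$ with $k\geq2$. So it suffices to recall why $U$ is a contracting self-similar group.

Let $\phi$ multiply the $(i,j)$ entry by $2^{j-i}$. Then $\phi(U)$ has finite index in $U$, and $\bigcap_m\phi^m(U)=1$. For a left transversal $(r_a)_{a\in X}$, the equations $gr_a=r_{g(a)}\phi(g|_a)$ define a faithful self-similar action.

Give $UT_k(\mathbb R)$ the left-invariant Riemannian metric for which the matrix units in the Lie algebra are orthonormal. Then $\phi^{-1}$ is $\frac12$-Lipschitz. Distances from the identity therefore satisfy $\|g|_a\|\le\frac12\|g\|+\mathrm{const}$. Since $U$ is discrete, the action is contracting.

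### Baumslag–Solitar groups

Apply the self-similar construction to the $m$-adic adding machine $a$, which generates a contracting group. The maps $c_i(\xi)=i\xi$, for $i\in X=\{0,\dots,m-1\}$, satisfy $c_ia=a^mc_i$, and their images partition $O$.

By density, the table maps $\hat a$ and $\hat c_i$ satisfy the same relations on the clopen set $U=\operatorname{dom}\hat a$, and the images of the $\hat c_i$ partition $U$. On $U\times X^{\mathbb N}$ define
$$\alpha(y,\zeta)=(\hat ay,\zeta),\qquad\theta(y,i\zeta)=(\hat c_iy,\zeta).$$
Encode $X$ by a complete prefix code and extend both maps by the identity. They become elements of $(n+1)V$ with $\theta\alpha\theta^{-1}=\alpha^m$.

The element $\alpha$ has infinite order. Every nontrivial normal subgroup of $BS(1,m)=\mathbb Z[1/m]\rtimes\mathbb Z$ contains a nonzero integer of $\mathbb Z[1/m]$. So the resulting homomorphism from $BS(1,m)$ is injective. ∎

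## 8. Proof of Theorem C

Asymptotic dimension was used as an obstruction to embeddings in $nV$ by Matte Bon [14], and we use it in the same way.

Let $H$ have generators $a_1,b_1,\dots,a_n,b_n,z$, where $[a_i,b_i]=z$ and all other pairs of generators commute. Commutators in $H$ are given by the standard symplectic form on $H/\langle z\rangle=\mathbb Z^{2n}$. Suppose that $H\le nV$.

Fix $N\ge1$ and put $N'=2nN^2$. The set of points moved by $z^{N'!}$ is open and nonempty. Choose a point $\xi$ in it with no eventually periodic coordinate. Then $z^j\xi\ne\xi$ for $0<|j|\le N'$.

The tail-equivalence class of each coordinate of $\xi$ is a $3$-regular tree, with edges given by deleting the first bit. The orbit of $\xi$ lies in the product $\mathcal T$ of these $n$ trees. Each element of $nV$ moves points of $\mathcal T$ a bounded distance, with a bound independent of $\xi$.

Consider the elements of $H$ that fix $\xi$ and whose images in $\mathbb Z^{2n}$ have sup norm at most $N$. Let $U\le\mathbb R^{2n}$ be the span of these images. The commutator of two such elements is a power $z^j$ that fixes $\xi$, with $|j|\le N'$. It is therefore trivial, so $U$ is isotropic.

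Every Lagrangian subspace is transverse to one of the $2^n$ coordinate Lagrangians [1, §41]. So we can choose $c_i\in\{a_i,b_i\}$ whose images span a subspace meeting $U$ trivially. The map
$$\{0,\dots,N\}^{n+1}\to\mathcal T,\qquad(j_0,\dots,j_n)\mapsto z^{j_0}c_1^{j_1}\cdots c_n^{j_n}\xi$$
is then injective. Since $z,c_1,\dots,c_n$ commute, it is $r$-Lipschitz for the sup metric, with $r$ independent of $N$.

A product of $n$ trees has asymptotic dimension at most $n$. Thus $\mathcal T$ can be coloured with $n+1$ colours so that monochromatic $r$-connected sets have bounded diameter, and hence bounded cardinality. The bound is independent of $N$.

Pull this colouring back to the grid. By the Hex theorem [12], every colouring of $\{0,\dots,N\}^{n+1}$ with $n+1$ colours has a monochromatic path, with steps of sup norm one, joining two opposite faces. Such a path has at least $N+1$ points, which is a contradiction for large $N$. ∎
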